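\documentclass[oneside, a4paper, 10pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Sur}{\operatorname{Sur}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\cok}{\operatorname{cok}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gen}{\mathrm{gen}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
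\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{\large\textbf{MIXED MOMENTS OF CLASS GROUPS AND $L$-FUNCTIONS\\ OVER FUNCTION FIELDS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the odd part of the class group of a random quadratic extension of $\F_q(t)$ is independent of its $L$-functions, in the sense of mixed moments. Each mixed moment is shown to factor, with a power saving, for every fixed $q$ which is large in terms of that moment. The $L$-functions may be quadratic Dirichlet $L$-functions, or quadratic twists of elliptic curves or of any tame pure $2$-adic Galois representation. The same holds for statistics of their zeros and for the moments of the $2$-part of the class group. The proof reduces the relevant local systems modulo $2$, where they are built from permutation representations. The vanishing of homology that is then needed is deduced from the stability theorem of Landesman and Levy by a finite Fourier transform.
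\end{abstract}

\section{Introduction} \label{Sec1}

Two sets of conjectures describe a random quadratic field, and both can be phrased in terms of moments. The Cohen--Lenstra heuristics \cite{CL84} predict the average number of surjections from the class group onto an abelian group of odd order. The conjectures of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS05} predict the averages of products of $L$-values. If the class group and the $L$-function are independent, then their mixed moments should factor. In this paper we prove that they do over $\F_q(t)$.

Let $q$ be an odd prime power and $S$ a finite, possibly empty, set of closed points of the affine line over $\F_q$. For odd $n \geq 3$, let $\Pol_n$ be the set of monic squarefree $f \in \F_q[t]$ of degree $n$ with no zero in $S$, and let $\EE$ denote the average over $\Pol_n$. Let $C_f$ be the smooth projective curve $y^2=f(t)$, let $J_f$ be its Jacobian and let $\chi_f$ be the associated quadratic character. The group $\Cl_f = J_f(\F_q)$ is the class group of $\F_q[t,\sqrt{f}]$.

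For large fixed $q$, both kinds of moments are now known. Landesman and Levy computed the first kind, building on the work of Ellenberg, Venkatesh and Westerland \cite{EVW16}. The second kind was computed by Bergstr\"om, Diaconu, Petersen and Westerland together with Miller, Patzt, Petersen and Randal-Williams.

\begin{theorem} \label{thm1a}
Let $S = \emptyset$ and let $n \to \infty$ through odd integers.
\begin{enumerate}
\item (\cite[Theorem 1.2.1]{LL24}) Let $H$ be a finite abelian group of odd order. If $q$ is prime to $|H|$ and large in terms of $H$, then $\EE(\#\Sur(\Cl_f,H)) \to |(\wedge^2 H)[q-1]|$.
\item (\cite{BDPW23}, \cite{MPPR24}) If $q$ is large in terms of $r$, then $\EE(L(\frac12,\chi_f)^r)$ is given by the conjectured polynomial in $n$ of degree $r(r+1)/2$, up to an exponentially small error.
\end{enumerate}
\end{theorem}

Neither statement says how the two objects are distributed together. Lee \cite{Lee24} used mixed moments to determine joint distributions of random groups. He proved several independence results for cokernels of random matrices in this way, and expressed the hope of new applications to number theory. We follow this point of view, with the Frobenius of $C_f$ in place of a random matrix.

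We allow a large class of $L$-functions. Put $U = \mathbb{A}^1 \setminus S$ and fix an isomorphism $\iota : \overline{\Q}_2 \to \C$.

\begin{definition} \label{def1b}
A \textit{$2$-adic system} on $U$ is a lisse sheaf $\pi$ of free $\OO$-modules on $U$ which is $\iota$-pure of weight $0$ and tamely ramified along $S \cup \{\infty\}$. Here $\OO$ is the ring of integers of a finite extension of $\Q_2$. The \textit{size} of $\pi$ is the maximum of its rank and the order of the geometric monodromy group of its reduction $\overline{\pi}$ modulo the maximal ideal.
\end{definition}

We write $L(s,\pi \otimes \chi_f)$ for the $L$-function of the twist, with the Euler factors at all places. Its central point is $s = \frac12$. The constant sheaf gives $L(s,\chi_f)$. In characteristic at least $5$, an elliptic curve with good reduction on $U$ gives a system of size at most $6$. Our first result is the following.

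\begin{theorem} \label{thm1c}
For every integer $\kappa \geq 2$ there are $C, \delta > 0$ with the following property. Let $H$ be a finite abelian group of odd order, $P$ a finite abelian $2$-group and $\pi_1, \hdots, \pi_r$ be $2$-adic systems on $U$. Suppose that $|H|$, $|P|$, $r$, $\deg S$ and the sizes of the $\pi_i$ are at most $\kappa$, and that $q \geq C$ is prime to $|H|$. Put
$$
\Phi(f) = \#\Sur(\Cl_f,P) \prod_{i=1}^{r} L(s_i, \pi_i \otimes \chi_f).
$$
Then for all sufficiently large odd $n$ we have, uniformly in $\operatorname{Re} s_i \geq \frac12$,
$$
\Big| \, \EE\big(\#\Sur(\Cl_f,H) \, \Phi\big) - |(\wedge^2 H)[q-1]| \cdot \EE(\Phi) \, \Big| \leq q^{-\delta n}.
$$
\end{theorem}

With Theorem \ref{thm1a}(2), this gives an asymptotic formula for $\EE(\#\Sur(\Cl_f,H) L(\frac12,\chi_f)^r)$, including all lower order terms. For an elliptic curve, it shows that the Cohen--Lenstra moments are uncorrelated with the powers of the central values of the quadratic twists. For $r=0$, it shows that the $(H \times P)$-moment of $\Cl_f$ is asymptotically the product of the $H$-moment and the $P$-moment.

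Theorem \ref{thm1c} is a special case of a more flexible statement. Let $T_f$ be the prime-to-$q$ Tate module of $J_f$. We make it a $\Z[z]$-module by letting $z$ act as the Frobenius endomorphism $\varphi_f$. For a finite $\Z[z]$-module $H$ of order prime to $q$, define
$$
N_H(f) = \#\Sur_{\Z[z]}(T_f,H).
$$
If $z$ acts as the identity on $H$, then $N_H(f) = \#\Sur(\Cl_f,H)$. Suppose instead that $H = \prod_j H_j$ is an $\ell$-group and that $z$ acts on $H_j$ as an integer $t_j$, where the $t_j$ are distinct modulo $\ell$. Then $N_H(f) = \prod_j \#\Sur(\cok(\varphi_f - t_j),H_j)$, which is the product that underlies \cite[Theorem 1.5]{Lee24}. For a $2$-adic system $\pi$, define
$$
\Lambda_f(u,\pi) = \prod_{v \in U} \det\big(1 - \chi_f(v) (q^{-1/2}u)^{\deg v} \Fr_v \mid \pi \big)^{-1}.
$$

\begin{definition} \label{def1d}
A \textit{basic statistic of complexity $\kappa$} is a product of at most $\kappa$ functions on $\Pol_n$, each of one of the following types.
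\begin{itemize}
\item[(a)] The coefficient of $u^j$ in $\Lambda_f(u,\pi)$ or in $\Lambda_f(u,\pi)^{-1}$, where $j \leq \kappa n$ and $\pi$ has size at most $\kappa$.
\item[(b)] The value $\chi_f(v)$ at a point $v \in S$.
\item[(c)] The number $N_P(f)$, where $|P| \leq \kappa$ is a power of $2$.
\end{itemize}
Let $\St_\kappa$ be the set of complex linear combinations $\sum_i c_i \Phi_i$ of basic statistics of complexity $\kappa$ with $\sum_i |c_i| \leq \kappa^n$.
\end{definition}

Besides products of $L$-values, these sets contain the polynomials in the linear statistics of the zeros, for test functions with arbitrary bounded Fourier support. See Lemma \ref{lem3e}.

\begin{theorem} \label{thm1e}
For every integer $\kappa \geq 2$ there are $C,\delta>0$ with the following property. Let $q \geq C$ and $n \geq C$ be odd, and let $H$ be a $\Z[z]$-module of order at most $\kappa$ and prime to $2q$. Then there is an integer $m = m(H,q,n)$ such that
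$$
|\EE(N_H \Phi) - m \, \EE(\Phi)| \leq q^{-\delta n}
$$
for every $S$ with $\deg S \leq \kappa$ and every $\Phi \in \St_\kappa$.
\end{theorem}

In Section \ref{Sec4} we pass from moments to distributions, in the order of limits used in \cite{EVW16}. Let $N$ be an odd positive integer. For an abelian group $G$ whose order divides a power of $N$, let
$$
\nu(G) = \frac{1}{|\Aut(G)|} \prod_{\ell \mid N} \prod_{i=1}^{\infty} (1-\ell^{-i}).
$$

\begin{theorem} \label{thm1f}
Fix $\kappa$, $N$, $G$ and $\varepsilon>0$. Let $q$ be sufficiently large with $\gcd(N,q(q-1))=1$, and let $n$ be odd and sufficiently large in terms of $q$. If $\deg S \leq \kappa$ and $\Phi \in \St_\kappa$ is non-negative with $\EE(\Phi) \geq 1$, then
$$
\left| \frac{\EE(\Phi \cdot \mathbf{1}_{\Cl_f[N^\infty] \cong G})}{\EE(\Phi)} - \nu(G) \right| \leq \varepsilon.
$$
\end{theorem}

For example, we can take $\Phi = 1+L(\frac12,\chi_f)^{2r}$. Thus the Cohen--Lenstra distribution persists when the fields are weighted towards very large central values.

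\begin{remark} \label{rmk1g}
We describe the closest earlier results. When $n$ is fixed and $q \to \infty$, questions of this kind reduce to monodromy computations; see \cite{KS99} and \cite{Ach06}. Wood \cite{Woo18} studied class groups under local conditions. Ellenberg and Shusterman \cite{ES26} averaged arithmetic functions of the conductor over families of covers with $q$ fixed. Ma \cite{Ma26} improved the error terms in the Cohen--Lenstra moments, and Wang \cite{Wan24} extended Theorem \ref{thm1a}(2) to ratios. The case $r=0$ of Theorem \ref{thm1c} involves only finite covers, so it might also be approached through the stable homology computed in \cite{LL25b}. For $r \geq 1$ the local systems have infinite monodromy, and we know of no earlier result for fixed $q$ on the critical line. Over $\Q$, the average $6$-torsion in the class group was recently computed by Koymans, Lemke Oliver, Sofos and Thorne \cite{KLST25}.

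As in Theorem \ref{thm1a}, our lower bound for $q$ depends on the moment. We therefore do not obtain an exact limiting distribution for a single $q$. We also make no claim about the correlation between the $2$-part of the class group and the $L$-values.
\end{remark}

By the trace formula, Theorem \ref{thm1e} follows from a vanishing range for the homology of $\KK \otimes \WW$. Here $\KK$ and $\WW$ are local systems on a configuration space, with traces $N_H - m$ and $\Phi$. We take $2$-adic coefficients and reduce modulo $2$. Then $\chi_f$ becomes trivial, and on a cover of odd degree $\WW$ is built from permutation representations of symmetric groups. Bounding twisted Betti numbers by modular ones is a known device in the topology of arrangements \cite{PS10}, and reduction modulo $2$ was applied to the vanishing of $L(\frac12,\chi_f)$ in \cite{ELS20}.

This leaves us with the homology of dihedral Hurwitz spaces in characteristic $2$. The computations of stable homology in \cite{LL24, LL25a, LL25b} invert the order of the dihedral group, so they do not apply. However, the stability theorem of \cite{LL25a} is integral. In Section \ref{Sec2} we deduce the required vanishing from it, using the Fourier transform on $H^1(C_f,H)$. This symmetry is familiar from the Weil representation and from electric--magnetic duality in finite gauge theory. Theorems \ref{thm1c} and \ref{thm1e} are proved in Section \ref{Sec3}.

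\section{Homology of Hurwitz spaces modulo $2$} \label{Sec2}

In this section $k$ is a finite field of characteristic $2$, $A$ is a finite abelian group of odd order and $n$ is odd. Our goal is Theorem \ref{thm2e}.

\subsection{The Burau lattice} \label{Sub21}

For any abelian group $R$, the braid group $B_n$ acts on $R^n$. The generator $\sigma_i$ acts by
\begin{equation} \label{eq2a}
(x_i,x_{i+1}) \longmapsto (x_{i+1}, \, 2x_{i+1}-x_i).
\end{equation}
This substitution preserves $x_i - x_{i+1}$ and $x_i \wedge x_{i+1}$. Hence the action preserves
$$
\partial(x) = \sum_{i} (-1)^{i+1} x_i \in R, \qquad \omega(x) = \sum_{i<j} (-1)^{i+j} x_i \wedge x_j \in \wedge^2 R.
$$
It also commutes with adding a constant to all entries. Taking $R = \Z^2$, we see that the alternating form
$$
\langle x,y \rangle = \sum_{i<j} (-1)^{i+j}(x_iy_j - x_jy_i)
$$
on $\Z^n$ is invariant. Put $\Omega_n(R) = \ker \partial = \Omega_n(\Z) \otimes R$. We embed $\Omega_n(\Z)$ in $\Omega_{n+2}(\Z)$ by appending two zeros, and define
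$$
e = (0,\hdots,0,1,1), \qquad e' = (1,\hdots,1,1,0)
$$
in $\Omega_{n+2}(\Z)$.

\begin{lemma} \label{lem2a}
The vectors $e$ and $e'$ are fixed by $B_n$ and satisfy $\langle e,e' \rangle = 1$. The lattice $\Omega_{n+2}(\Z)$ is the orthogonal sum of $\Omega_n(\Z)$ and $\Z e \oplus \Z e'$. In particular $\Omega_n(\Z)$ is unimodular, and
\begin{equation} \label{eq2b}
\omega(x + \alpha e + \beta e') = \omega(x) + \alpha \wedge \beta \qquad (x \in \Omega_n(A), \ \alpha,\beta \in A).
\end{equation}
\end{lemma}

\begin{proof}
Both vectors are constant on the first $n$ coordinates, so they are fixed by $B_n$. Their last two coordinates form a basis of $\Z^2$, which gives the direct sum decomposition. From the definition, $\langle e,e' \rangle = 1$, and for $y \in \Z^n$ we have $\langle e,y \rangle = 0$ and $\langle e',y \rangle = \partial(y)$. Unimodularity follows by induction from $\Omega_1(\Z)=0$. Finally, $2\omega(x)$ is the value at $(x,x)$ of the tensor product of $\langle \, , \rangle$ with $\wedge : A \times A \to \wedge^2 A$. This gives (\ref{eq2b}), because $|A|$ is odd.
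\end{proof}

Let $\Omega_n^{\gen}(A) \subset \Omega_n(A)$ be the set of tuples whose entries generate $A$. Since $\partial(x)=0$ and $n$ is odd, it is equivalent to require that the differences $x_i - x_j$ generate $A$. Define
$$
K_n(A) = \ker\big(k[\Omega_n(A)] \to k[\Omega_n(A)/B_n]\big),
$$
and define $K_n^{\gen}(A)$ in the same way from $\Omega_n^{\gen}(A)$. Sorting tuples by the subgroup they generate gives
\begin{equation} \label{eq2c}
K_n(A) = \bigoplus_{A' \leq A} K_n^{\gen}(A').
\end{equation}
The module $K_n(A)$ is spanned by the elements $gv - v$ with $g \in B_n$ and $v \in k[\Omega_n(A)]$. So every $B_n$-equivariant endomorphism of $k[\Omega_n(A)]$ preserves it.

\subsection{Stability} \label{Sub22}

A \textit{rack} is a set $c$ with an operation $\triangleright$ such that each map $y \mapsto x \triangleright y$ is an automorphism of $(c,\triangleright)$. The \textit{order} of $x$ is the order of this automorphism. The \textit{components} of $c$ are the orbits of the group generated by these automorphisms. Braids act on tuples in $c$ by $(x_i,x_{i+1}) \mapsto (x_{i+1}, x_{i+1} \triangleright x_i)$.

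Suppose that $c$ has components $c_1,\hdots,c_v$. Let $\operatorname{CHur}^c_{n_1,\hdots,n_v}$ be the homotopy quotient, by the braid group, of the set of tuples which generate $c$ and have $n_j$ entries in $c_j$. We use the following theorem of Landesman and Levy.

\begin{theorem} \label{thm2b}
(\cite[Theorem 1.4.1]{LL25a}) Let $c$ be a finite rack with components $c_1,\hdots,c_v$. There are constants $I$ and $J$, depending only on $|c_1|$ and the maximal order of an element of $c_1$, with the following property. If $n_1 > Ii+J$, then appending any fixed element of $c_1$ to a tuple induces an isomorphism
$$
H_i(\operatorname{CHur}^c_{n_1,n_2,\hdots,n_v};\Z) \to H_i(\operatorname{CHur}^c_{n_1+1,n_2,\hdots,n_v};\Z).
$$
\end{theorem}

The same then holds with coefficients in $k$. It will be important that $I$ and $J$ do not depend on the other components. Fix an integer $b$, and fix $I,J \geq 1$ which are valid whenever $|c_1| \leq b$ and the elements of $c_1$ have order at most $2$.

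Let $\Sigma$ be the complement of $d \geq 0$ points in $\C$. Its fundamental group $F_d$ is free on the standard loops. Let $\Gamma_n$ be the fundamental group of the unordered configuration space $\Conf_n(\Sigma)$. Filling in the punctures gives a surjection $\Gamma_n \to B_n$.

Let $D_1,\hdots,D_t$ be finite transitive right $F_d$-sets, which we also view as connected coverings of $\Sigma$, and put $D = \bigsqcup_j D_j$. We assume that $|A||D_1| \leq b$. Let $\mu = (\mu_1,\hdots,\mu_t)$ be a tuple of positive integers with sum $n$. Let $D_\mu \subset D^n$ be the set of tuples with $\mu_j$ entries in $D_j$. This is a $\Gamma_n$-set, because it is the fiber of the covering of $\Conf_n(\Sigma)$ which parametrizes lifts of the $n$ points to $D$ with $\mu_j$ of them in $D_j$.

To apply Theorem \ref{thm2b}, we first allow the punctures to move. Let $F' \leq F_d$ be a characteristic subgroup of finite index which acts trivially on $D$ and lies in the kernel of $F_d \to (\Z/2\Z)^d$. Put $Q = F_d/F'$, and let $\mathbf{g} = (g_1,\hdots,g_d) \in Q^d$ be the tuple of images of the standard loops. The $g_i$ are pairwise non-conjugate. So the stabilizer $\Delta(F')$ of $\mathbf{g}$ in $B_d$ consists of pure braids.

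Let $G_n \leq B_{d+n}$ be the group of braids whose first $d$ strands end where they begin and form an element of $\Delta(F')$. The Fadell--Neuwirth fibration gives an exact sequence
\begin{equation} \label{eq2d}
1 \to \Gamma_n \to G_n \to \Delta(F') \to 1.
\end{equation}
Forgetting the first $d$ strands gives a homomorphism $G_n \to B_n$.

Let $Z \subset Q$ be the union of the conjugacy classes of the $g_i$. We make $c = (A \times D) \sqcup Z$ into a rack by setting
\begin{align*}
(a,\tau) \triangleright (a',\tau') &= (2a-a',\tau'), & (a,\tau) \triangleright g &= g, \\
g \triangleright (a,\tau) &= (a,\tau g), & g \triangleright g' &= g^{-1}g'g.
\end{align*}
Its components are the sets $A \times D_j$ and the conjugacy classes in $Z$. The elements of $A \times D_1$ have order at most $2$.

The group $G_n$ preserves $\{\mathbf{g}\} \times (A \times D)^n \subset c^{d+n}$. It acts diagonally on $A^n \times D^n$, and its action on $A^n$ is (\ref{eq2a}) composed with $G_n \to B_n$. The $D$-label of a strand changes only when it passes behind one of the first $d$ strands, and then it changes by the monodromy around that strand. So the restriction to $\Gamma_n$ of the action on $D_\mu$ is the covering action described above.

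Fix $i \geq 0$ and put
$$
M_\mu(A) = H_i(G_n, K_n(A) \otimes k[D_\mu]), \qquad M^{\gen}_\mu(A) = H_i(G_n, K^{\gen}_n(A) \otimes k[D_\mu]).
$$
Write $\mu^+ = (\mu_1+2,\mu_2,\hdots,\mu_t)$ and fix $\tau \in D_1$. For $\alpha,\beta \in A$, consider the map
\begin{equation} \label{eq2e}
\Omega_n(A) \times D_\mu \to \Omega_{n+2}(A) \times D_{\mu^+}, \qquad (x,w) \mapsto (x + \alpha e + \beta e', \, (w,\tau,\tau)).
\end{equation}
It is equivariant for the inclusion $G_n \to G_{n+2}$. So it induces a map
$$
s_{\alpha,\beta} : M_\mu(A) \to M_{\mu^+}(A),
$$
which carries $M^{\gen}_\mu(A)$ into $M^{\gen}_{\mu^+}(A)$.

\begin{proposition} \label{prop2c}
If $\mu_1 > I(i+1)+J$, then $s_{\alpha,\beta} : M^{\gen}_\mu(A) \to M^{\gen}_{\mu^+}(A)$ is an isomorphism for all $\alpha,\beta \in A$.
\end{proposition}

\begin{proof}
Consider the tuples in $c^{d+n}$ whose subsequence of entries in $Z$ lies in the $B_d$-orbit of $\mathbf{g}$. The group $B_{d+n}$ acts transitively on the possible pairs formed by this subsequence and its set of positions. The stabilizer of $(\mathbf{g},\{1,\hdots,d\})$ is $G_n$. So these tuples form the $B_{d+n}$-set induced from the $G_n$-set $A^n \times D^n$.

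For $x \in A^n$ and $w \in D_\mu$, the entries of $(\mathbf{g},x,w)$ generate a group of automorphisms of $c$. It acts on $A \times D$ through the product of $Q$ and the group generated by the reflections $a \mapsto 2x_j - a$. Since $|A|$ is odd, the entries generate $c$ if and only if the differences $x_j - x_{j'}$ generate $A$. By Shapiro's lemma, the homology of $G_n$ with coefficients in the permutation module on such pairs $(x,w)$ is the homology of a union of components of $\operatorname{CHur}^c$.

Appending an element of $A \times D_1$ does not change the subsequence of entries in $Z$, and it changes $\partial(x)$ by a constant. So Theorem \ref{thm2b} applies to this union of components, and to each value of $\partial$ separately. The map (\ref{eq2e}) adds $\beta$ to all entries of $x$ and then appends $(\alpha+\beta,\tau)$ and $(\alpha,\tau)$. Therefore it induces isomorphisms on
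$$
H_j(G_n, k[\Omega_n^{\gen}(A)] \otimes k[D_\mu]) \qquad (j \leq i+1).
$$

Taking $A=0$, we get isomorphisms on $H_j(G_n,k[D_\mu])$ for $j \leq i+1$. Taking $d=0$, $|D|=1$ and $j=0$, we get a bijection $\Omega_n^{\gen}(A)/B_n \to \Omega_{n+2}^{\gen}(A)/B_{n+2}$. Now tensor the exact sequence
$$
0 \to K_n^{\gen}(A) \to k[\Omega_n^{\gen}(A)] \to k[\Omega_n^{\gen}(A)/B_n] \to 0
$$
with $k[D_\mu]$, and apply the five lemma to the long exact sequences in homology.
\end{proof}

\subsection{Vanishing} \label{Sub23}

We now show that the maps $s_{\alpha,\beta}$ satisfy linear relations which are incompatible with their being invertible on a nonzero space.

\begin{proposition} \label{prop2d}
If $\mu_1 > I(i+1)+J$, then $M_\mu(A)=0$.
\end{proposition}

\begin{proof}
We may enlarge $k$ so that it contains the $|A|$-th roots of unity. We use induction on $|A|$. The case $A=0$ is clear, so assume that $A \neq 0$. By (\ref{eq2c}) and the induction hypothesis, $M_\mu(A) = M_\mu^{\gen}(A)$ whenever $\mu_1 > I(i+1)+J$. By Proposition \ref{prop2c}, every $s_{\alpha,\beta}$ is then an isomorphism in this range.

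\medskip
\textbf{Step 1. Braid relations.} A braid on the appended strands commutes with $G_n$, and it acts trivially on the homology of the larger group. So two ways of appending labels which differ by such a braid induce the same map in homology. Exchanging the two appended strands sends $(\alpha+\beta,\alpha)$ to $(\alpha,\alpha-\beta)$. Hence
\begin{equation} \label{eq2f}
s_{\alpha,\beta} = s_{\alpha-\beta,\beta}.
\end{equation}
On three strands, the braid $\sigma_2\sigma_1^2\sigma_2$ sends $(a,a,y)$ to $(2y-a,2y-a,y)$. Applying it to the first three of the appended labels $(a,a,y,y)$, we get $s_{y,0} \, s_{a,0} = s_{y,0} \, s_{2y-a,0}$. We cancel the isomorphism $s_{y,0}$ and take $y = a/2$. This gives
\begin{equation} \label{eq2g}
s_{a,0} = s_{0,0} \qquad (a \in A).
\end{equation}

\textbf{Step 2. The Fourier transform.} Choose a symmetric perfect pairing $\lambda : A \times A \to k^\times$. Its tensor product with $\langle \, , \rangle$ is a $B_n$-invariant pairing $(\, ,) : \Omega_n(A) \times \Omega_n(A) \to k^\times$. It is perfect by Lemma \ref{lem2a}. Define an operator on $k[\Omega_n(A)]$ by
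$$
\mathcal{F}[x] = \sum_{y \in \Omega_n(A)} (x,y) [y].
$$
It commutes with $B_n$, and it is invertible because $|A|$ is odd. So it induces an automorphism of $M_\mu(A)$, and likewise of $M_{\mu^+}(A)$. For $x \in \Omega_n(A)$ and $a \in A$, Lemma \ref{lem2a} gives
$$
\mathcal{F}[x+ae] = \sum_{\alpha,\beta \in A} \lambda(a,\beta) \sum_{y \in \Omega_n(A)} (x,y) [y+\alpha e + \beta e'].
$$
In homology this says that
$$
\mathcal{F} \, s_{a,0} \, \mathcal{F}^{-1} = \sum_{\beta \in A} \lambda(a,\beta) \sum_{\alpha \in A} s_{\alpha,\beta}.
$$
The left side does not depend on $a$, by (\ref{eq2g}). By the orthogonality of characters,
\begin{equation} \label{eq2h}
\sum_{\alpha \in A} s_{\alpha,\beta} = 0 \qquad (\beta \neq 0).
\end{equation}

\textbf{Step 3. Twisting by $\omega$.} For a character $\psi : \wedge^2 A \to k^\times$, define $\Theta_\psi[x] = \psi(\omega(x))[x]$. This is another $B_n$-equivariant automorphism. By (\ref{eq2b}), we have $\Theta_\psi \, s_{\alpha,\beta} \, \Theta_\psi^{-1} = \psi(\alpha \wedge \beta) s_{\alpha,\beta}$. Conjugating (\ref{eq2h}) by $\Theta_\psi$ and averaging over $\psi$, we get
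$$
\sum_{\alpha \, : \, \alpha \wedge \beta = 0} s_{\alpha,\beta} = 0 \qquad (\beta \neq 0).
$$

Choose $\beta$ of maximal order, and write $A = \langle \beta \rangle \oplus A'$. The map $\alpha \mapsto \alpha \wedge \beta$ identifies $A'$ with the summand $A' \otimes \langle \beta \rangle$ of $\wedge^2 A$. So $\alpha \wedge \beta = 0$ if and only if $\alpha \in \langle \beta \rangle$. By (\ref{eq2f}), the last sum equals $|\langle \beta \rangle| \, s_{0,\beta}$. Thus the isomorphism $s_{0,\beta}$ is zero, and $M_\mu(A)=0$.
\end{proof}

It remains to stop the punctures from moving. For this we use the congruence subgroup property of pure braid groups (\cite{DDH89}; see also \cite{McR12}). It says that every subgroup of finite index in the pure braid group on $d$ strands contains $\Delta(F')$ for some characteristic subgroup $F' \leq F_d$ of finite index.

\begin{theorem} \label{thm2e}
If $|A||D_1| \leq b$ and $\mu_1 > I(i+1)+J$, then
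$$
H_i(\Gamma_n, K_n^{\gen}(A) \otimes k[D_\mu]) = 0.
$$
The constants $I$ and $J$ depend only on $b$.
\end{theorem}

\begin{proof}
Suppose not. Let $j \leq i$ be minimal such that $M = H_j(\Gamma_n, K_n^{\gen}(A) \otimes k[D_\mu])$ is nonzero. Choose any $F'$ as in Section \ref{Sub22}. By (\ref{eq2d}), the group $\Delta(F')$ acts on the finite set $M$. By the congruence subgroup property, we may shrink $F'$ so that this action is trivial. This does not change $I$ and $J$. The Hochschild--Serre spectral sequence of (\ref{eq2d}) and the minimality of $j$ now give
$$
H_j(G_n,K_n^{\gen}(A) \otimes k[D_\mu]) \cong M.
$$
This contradicts Proposition \ref{prop2d}.
\end{proof}

\section{Mixed moments of class groups and $L$-functions} \label{Sec3}

In this section we prove Theorems \ref{thm1e} and \ref{thm1c}. Put $d = \deg S \leq \kappa$ and $\overline{U} = U_{\overline{\F}_q}$. Let $\Conf_n(U)$ be the space of monic squarefree polynomials of degree $n$ with no zero in $S$. It is smooth of dimension $n$, and its set of $\F_q$-points is $\Pol_n$. We choose one coefficient ring $\OO$ which contains $\sqrt{q}$ and over which all the systems under consideration are defined. Let $k$ be its residue field. A bar over a sheaf denotes reduction to $k$. The constants $C_1, C_2, \hdots$ depend only on $\kappa$.

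\subsection{The sheaves} \label{Sub31}

Let $H$ be as in Theorem \ref{thm1e}. If $z$ does not act invertibly on $H$, then $N_H = 0$ and we take $m=0$. Otherwise we view $H$ as a Galois module over $\F_q$, with Frobenius acting as $z$. The surjections $T_f \to H$ then form a finite \'etale cover $\rho : E \to \Conf_n(U)$, which has $N_H(f)$ rational points above $f$.

Let $m$ be the number of geometric components of $E$ which are defined over $\F_q$. It does not depend on $S$, because enlarging $S$ replaces the smooth scheme $E$ by a dense open subscheme. Define
$$
\KK = \ker\big(\rho_* \OO \to \OO[\pi_0(E_{\overline{\F}_q})]\big).
$$
This is a lisse sheaf of free $\OO$-modules, of weight $0$ and rank at most $|H|^n$. Its trace function is $N_H - m$.

Next we attach a sheaf to each function in Definition \ref{def1d}.

\begin{itemize}
\item[(a)] Let $U_f$ be the complement of the zeros of $f$ in $\overline{U}$. The sheaf $\pi \otimes \chi_f$ on $U_f$ is tame, and the deleted points of $\mathbb{P}^1$ form a divisor which is \'etale over $\Conf_n(U)$. So the modules $H^1_c(U_f,\pi \otimes \chi_f)(\frac12)$ form a lisse sheaf $W_\pi$ on $\Conf_n(U)$. It is torsion-free because $H^0_c(U_f,\overline{\pi})=0$. The group $H^2_c(U_f,\pi \otimes \chi_f)$ is torsion, because the inertia at a zero of $f$ acts by $-1$. Hence $W_\pi$ has rank $(n+d-1)\operatorname{rank}(\pi)$, and
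$$
\Lambda_f(u,\pi) = \det(1 - u\Fr_f \mid W_\pi).
$$
Up to sign, the coefficients of $u^j$ in $\Lambda_f$ and $\Lambda_f^{-1}$ are the traces on $\wedge^j W_\pi$ and $\Sym^j W_\pi$. These sheaves have weights at most $0$ by \cite[3.3.1, 3.3.10]{Del80}.

\item[(b)] The function $\chi_f(v)$ is the trace of the quadratic Kummer sheaf of the resultant of $v$ and $f$.

\item[(c)] We may again assume that $z$ acts invertibly on $P$. By M\"obius inversion, $N_P$ is a bounded integral combination of the functions $\#\Hom_{\Z[z]}(T_f,P')$ for submodules $P' \leq P$. So we may use $\#\Hom_{\Z[z]}(T_f,P)$ in place of $N_P$. This is the trace of the permutation sheaf with stalks $\OO[\Hom(T_f,P)]$.
\end{itemize}

It is therefore enough to treat the trace function of a tensor product $\WW$ of at most $\kappa$ of these sheaves.

\subsection{Reduction modulo $2$} \label{Sub32}

We now work over $\overline{\F}_q$. Consider the direct sum of the reductions $\overline{\pi}$ of the systems which occur in $\WW$. Its geometric monodromy group has order at most $\kappa^\kappa$. Let $X \to \overline{U}$ be the cover corresponding to a Sylow $2$-subgroup. It is connected and tame, and its degree is odd. On $X$, each $\overline{\pi}$ is a successive extension of constant sheaves of rank one.

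Let $Y \to \Conf_n(\overline{U})$ be the finite \'etale cover which parametrizes a polynomial $f$ together with a lift to $X$ of each zero of $f$. Its degree $(\deg X)^n$ is odd. Ordering the zeros gives an $S_n$-cover of $Y$. This cover is open in $X^n$, so it is connected. We may therefore regard $k[S_n]$-modules as lisse sheaves on $Y$, and simple modules give simple sheaves.

Let $\Pi = k^n$ be the permutation module. Since $n$ is odd, we have $\Pi = k \oplus V$, where $V$ is the simple module of vectors with sum zero. For $\mu = (\mu_1,\hdots,\mu_t)$ with sum $n$, let $\Pi_\mu$ be the permutation module on the colorings of $\{1,\hdots,n\}$ in which the color $j$ is used $\mu_j$ times.

\begin{lemma} \label{lem3a}
Let $\pi$ be a system of rank $r$ which occurs in $\WW$. On $Y$, the semisimplification of $\overline{W}_\pi$ is a direct summand of $\Pi^{\oplus r} \oplus k^{\oplus a}$ for some $a \leq r(n+d)$.
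\end{lemma}

\begin{proof}
The reduction of $\chi_f$ is trivial. So the universal coefficient sequence embeds $\overline{W}_\pi$ in the lisse sheaf with stalks $H^1_c(U_f,\overline{\pi})$. Excision gives an exact sequence of sheaves with stalks
$$
0 \to \bigoplus_{f(x)=0} \overline{\pi}_x \to H^1_c(U_f,\overline{\pi}) \to H^1_c(\overline{U},\overline{\pi}) \to 0.
$$
The last term is constant. On $Y$ each zero $x$ comes with a lift to $X$. So the filtration of $\overline{\pi}|_X$ induces a filtration of the first term with $r$ successive quotients isomorphic to $\Pi$. Thus the composition factors of $\overline{W}_\pi$ on $Y$ are at most $r$ copies of $V$, together with at most $\operatorname{rank}(W_\pi)$ copies of $k$.
\end{proof}

\begin{lemma} \label{lem3b}
Let $P$ be an abelian group of order $2^r$. On $Y$, the sheaf with stalks $k[\Hom(T_f,P)]$ has a filtration whose associated graded sheaf is $(\wedge^* V)^{\otimes r}$.
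\end{lemma}

\begin{proof}
The case $r=0$ is clear. Otherwise choose $P_0 \leq P$ of order $2$. Put $R = \Hom(T_f,P)$ and $R_0 = \Hom(T_f,P_0)$. Since the $2$-adic Tate module is free, $R/R_0 = \Hom(T_f,P/P_0)$. The description of $J_f[2]$ by Weierstrass points gives $R_0 \otimes k \cong V$.

Let $\mathfrak{a}$ be the augmentation ideal of $k[R_0]$. As $R_0$ is an elementary abelian $2$-group, we have $\mathfrak{a}^j/\mathfrak{a}^{j+1} \cong \wedge^j(R_0 \otimes k)$. Since $k[R]$ is free over $k[R_0]$, multiplication gives isomorphisms
$$
\wedge^j V \otimes k[R/R_0] \cong \mathfrak{a}^j k[R]/\mathfrak{a}^{j+1}k[R].
$$
They are natural in the pair $(R,R_0)$, so they commute with monodromy. We conclude by induction on $r$.
\end{proof}

\begin{proposition} \label{prop3c}
There is $\eta>0$, depending only on $\kappa$, with the following property. On $Y$, the sheaf $\overline{\WW}$ has a filtration whose associated graded sheaf is a direct summand of a sheaf $\MM$ of rank at most $C_1^n$. The sheaf $\MM$ is a direct sum of sheaves $\Pi_\mu$, each with $\mu_1 \geq \eta n$.
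\end{proposition}

\begin{proof}
Tensor products, exterior powers and symmetric powers commute with reduction and with passing to the associated graded sheaf. They also take direct summands to direct summands. Apply Lemma \ref{lem3a} to the factors of type (a) and Lemma \ref{lem3b} to the factors of type (c). The factors of type (b) have trivial reduction. We obtain a filtration of $\overline{\WW}$ whose associated graded sheaf is a direct summand of a tensor product $\MM$ of at most $\kappa$ modules of the form
$$
\wedge^j(\Pi^{\oplus r} \oplus k^{\oplus a}), \qquad \Sym^j(\Pi^{\oplus r} \oplus k^{\oplus a}), \qquad (\wedge^* \Pi)^{\otimes r}.
$$
Here $r \leq \kappa$, $j \leq \kappa n$ and $a \leq \kappa(n+\kappa)$.

The module $\MM$ has a basis of monomials of total degree at most $\kappa^2 n$. There are at most $\kappa^2$ variables attached to each index $1,\hdots,n$, and at most $\kappa^2(n+\kappa)$ further variables which are fixed by $S_n$. In particular, the rank of $\MM$ is at most $2^{\kappa^2(3n+\kappa)}$. There are no signs in characteristic $2$, so $S_n$ permutes this basis.

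Given a monomial, color each index by the vector of exponents of the variables attached to it. The orbit of the monomial spans a copy of $\Pi_\mu$, where $\mu$ lists the multiplicities of the colors which occur. For at least $n/2$ indices the exponents have sum at most $2\kappa^2$. So some color occurs at least $\eta n$ times, where $\eta = \frac12 (2\kappa^2+1)^{-\kappa^2}$. We list this color first.
\end{proof}

\begin{lemma} \label{lem3d}
Let $I$ and $J$ be the constants of Theorem \ref{thm2e} for $b = \kappa^{\kappa+1}$. Then
$$
H^{2n-i}_c(Y,\overline{\KK} \otimes \Pi_\mu) = 0 \qquad \text{if } \mu_1 > I(i+1)+J.
$$
Moreover, $\sum_j \dim H^j_c(Y,\overline{\KK} \otimes \Pi_\mu) \leq C_2^n \dim \Pi_\mu$.
\end{lemma}

\begin{proof}
The pushforward of $\Pi_\mu$ to $\Conf_n(\overline{U})$ is the sheaf $k[D_\mu]$, formed as in Section \ref{Sub22} with $D_1 = \cdots = D_t = X$. So we must study the cohomology of $\overline{\KK} \otimes k[D_\mu]$ on $\Conf_n(\overline{U})$. We compare with characteristic $0$, following \cite[Section 7]{EVW16}.

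Lift the $d$ geometric points of $S$ to the ring of Witt vectors of $\overline{\F}_q$. The tame cover $X$ lifts, with geometrically connected generic fiber \cite[Expos\'e XIII]{SGA1}. The cover $E$ also lifts, because $|H|$ is prime to $q$.

The lifted ordered configuration space is the complement of a hyperplane arrangement in projective space, whose intersection lattice is the same on the two fibers. Its wonderful compactification is therefore smooth and proper, and the boundary is a relative normal crossings divisor. Every lisse $k$-sheaf on the complement is tame along this divisor by Abhyankar's lemma. So its cohomology maps isomorphically to that of each geometric fiber \cite[Expos\'e XIII]{SGA1}. By the Hochschild--Serre spectral sequence for $S_n$, the same holds on the unordered configuration space.

Applied to $H^0$ of $\rho_*k$, this identifies the components of $E$ on the two geometric fibers. Hence $\overline{\KK}$ lifts as well. Over $\C$, we have
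$$
\Hom(T_f,H) = H^1(C_f,H) = H^1(\C \setminus f^{-1}(0), H \otimes \chi_f),
$$
since $|H|$ is odd. Evaluating cocycles on the standard loops identifies this group with $H^n$ modulo constant tuples, and braids act by (\ref{eq2a}). This quotient is $\Omega_n(H)$, and the surjections correspond to $\Omega_n^{\gen}(H)$. As $\Gamma_n \to B_n$ is surjective, $\overline{\KK}$ corresponds to $K_n^{\gen}(H)$.

The space $\Conf_n(\Sigma)$ is aspherical. By Poincar\'e duality,
$$
\dim H^{2n-i}_c(Y,\overline{\KK} \otimes \Pi_\mu) = \dim H_i(\Gamma_n, K_n^{\gen}(H) \otimes k[D_\mu]).
$$
The first assertion now follows from Theorem \ref{thm2e}.

For the second assertion we use Fox--Neuwirth cells. Place the punctures on the real axis, so that $2d$ vertical half-lines cut $\Sigma$ into $d+1$ open strips. Stratify $\Conf_n(\Sigma)$ by the number of points on each half-line and, in each strip, by the ordered list of the sizes of the vertical columns of points. The strata are open cells, and there are at most $(n+1)^{3d+1}2^n$ of them. The total dimension of the compactly supported cohomology of a local system is at most this number times its rank. Our local system has rank at most $|H|^n (\deg X)^n \dim \Pi_\mu$.
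\end{proof}

\subsection{The mixed moments} \label{Sub33}

\begin{proof}[Proof of Theorem \ref{thm1e}]
Let $\WW$ be as in Section \ref{Sub31}, with trace function $\Phi$. Let $h_j$ be the rank of the $\OO$-module $H^j_c(\Conf_n(\overline{U}),\KK \otimes \WW)$. Then
\begin{align*}
h_j & \leq \dim H^j_c(\Conf_n(\overline{U}),\overline{\KK} \otimes \overline{\WW}) \\
& \leq \dim H^j_c(Y,\overline{\KK} \otimes \overline{\WW}) \\
& \leq \dim H^j_c(Y,\overline{\KK} \otimes \MM).
\end{align*}
The first inequality is the universal coefficient theorem. The second holds by transfer, since $Y$ has odd degree. The third follows from Proposition \ref{prop3c}.

Put $\delta_0 = \eta/(2I)$. If $n$ is large in terms of $\kappa$, then $\eta n > I(i+1)+J$ for all $i \leq \delta_0 n$. By Lemma \ref{lem3d}, we have $h_j = 0$ for $j \geq 2n - \delta_0 n$, and $\sum_j h_j \leq (C_1C_2)^n$.

The sheaf $\KK \otimes \WW$ has weights at most $0$. By \cite[3.3.1, 3.3.10]{Del80}, the eigenvalues of Frobenius on its $H^j_c$ have absolute value at most $q^{j/2}$. The Grothendieck--Lefschetz trace formula gives
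$$
\Big| \sum_{f \in \Pol_n} (N_H(f) - m) \Phi(f) \Big| \leq (C_1C_2)^n q^{n - \delta_0 n/2}.
$$
For large $q$ we have $|\Pol_n| \geq q^n(1 - (\kappa+1)/q) \geq q^n/2$. By linearity,
$$
|\EE((N_H - m)\Phi)| \leq C_3^n q^{-\delta_0 n/2}
$$
for every $\Phi \in \St_\kappa$. The theorem follows with $\delta = \delta_0/4$, once $q^{\delta} \geq C_3$.
\end{proof}

\begin{lemma} \label{lem3e}
For every $\kappa \geq 2$ there is $\kappa'$ such that the following functions lie in $\St_{\kappa'}$, whenever $\deg S$ and the size of $\pi$ are at most $\kappa$.
\begin{enumerate}
\item The sum and the product of two elements of $\St_\kappa$.
\item The value $L(s,\pi \otimes \chi_f)$, for $\operatorname{Re} s \geq \frac12$.
\item The power sum $\sum_i \gamma_i(f)^j$, for $1 \leq j \leq \kappa n$, where $\Lambda_f(u,\pi) = \prod_i (1-\gamma_i(f)u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate from the definition.

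For (2), the value $L(s,\pi \otimes \chi_f)$ is the product of $\Lambda_f(q^{1/2-s},\pi)$ and the Euler factors at $S \cup \{\infty\}$. The first factor is a combination of at most $\kappa(n+\kappa)$ coefficients of $\Lambda_f$, with weights of absolute value at most $1$. The eigenvalues of Frobenius on inertia invariants have absolute value at most $1$ \cite[1.8.1]{Del80}. So each remaining Euler factor is at most $(1-3^{-1/2})^{-\kappa}$ in absolute value. The factor at $v \in S$ depends only on the sign $\chi_f(v)$, so it has the form $a + a'\chi_f(v)$ with $a$ and $a'$ bounded. The factor at $\infty$ does not depend on $f$, because $f/t$ is a square in $\F_q((1/t))$.

For (3), the power sum is the coefficient of $u^j$ in $-u\Lambda_f'(u,\pi) \cdot \Lambda_f(u,\pi)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1c}]
By Lemma \ref{lem3e}, the function $\Phi$ lies in $\St_{\kappa'}$ for some $\kappa'$ depending only on $\kappa$. So Theorem \ref{thm1e} applies, with $z$ acting as the identity on $H$. It remains to identify $m$, which does not depend on $S$. Taking $S = \emptyset$ and $\Phi=1$, we get $|\EE(N_H) - m| \leq q^{-\delta n}$. Since $m$ is an integer, Theorem \ref{thm1a}(1) shows that
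\begin{equation} \label{eq3a}
m(H,q,n) = |(\wedge^2 H)[q-1]|
\end{equation}
for $q$ large in terms of $H$ and all sufficiently large odd $n$.
\end{proof}

\section{Joint distribution of class groups and $L$-functions} \label{Sec4}

In this section $N$ is odd and $q$ satisfies $\gcd(N,q(q-1))=1$. Let $\mathcal{A}$ be the set of isomorphism classes of abelian groups whose order divides a power of $N$. All moments of the measure $\nu$ on $\mathcal{A}$ are equal to $1$. If the $H$-moments of a sequence of probability measures on $\mathcal{A}$ tend to $1$ for every $H \in \mathcal{A}$, then the measures converge pointwise to $\nu$. This is due to Wood \cite{Woo19}, and it is the case $r=1$ of \cite[Theorem 1.3]{Lee24}.

\begin{proof}[Proof of Theorem \ref{thm1f}]
Suppose that the theorem is false. Then there is a sequence $q_j \to \infty$ such that, for each $j$, the inequality fails for arbitrarily large $n$. Choose a counterexample $(n_j,S_j,\Phi_j)$ with $n_j \geq j$. We take $n_j$ so large that (\ref{eq3a}) holds for all $H \in \mathcal{A}$ with $|H| \leq j$ for which $q_j$ is large enough. Then for each fixed $H \in \mathcal{A}$, we have $m(H,q_j,n_j) = 1$ for all large $j$.

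Give $f \in \Pol_{n_j}$ a probability proportional to $\Phi_j(f)$, and let $\nu_j$ be the resulting distribution of $\Cl_f[N^\infty]$. The $H$-moment of $\nu_j$ is $\EE(N_H\Phi_j)/\EE(\Phi_j)$. Apply Theorem \ref{thm1e} with complexity $\max(\kappa,|H|)$. Since $\EE(\Phi_j) \geq 1$, this moment tends to $1$. Hence $\nu_j(G) \to \nu(G)$, which is a contradiction.
\end{proof}

The positivity of $\Phi$ can be replaced by a bound on its mean square.

\begin{corollary} \label{cor4a}
Fix $\kappa$, $N$, $G \in \mathcal{A}$ and $\varepsilon>0$. Let $q$ be sufficiently large, and let $n$ be odd and sufficiently large in terms of $q$. If $\deg S \leq \kappa$, then every real-valued $\Phi \in \St_\kappa$ satisfies
$$
\big| \EE(\Phi \cdot \mathbf{1}_{\Cl_f[N^\infty] \cong G}) - \nu(G)\EE(\Phi) \big| \leq \varepsilon \max\big(1, \EE(\Phi^2)^{1/2}\big).
$$
\end{corollary}

\begin{proof}
Let $\sigma$ be the maximum on the right side, and put $\Phi_\pm = 1 + (1 \pm \Phi/\sigma)^2$. These functions are non-negative, lie in $\St_{\kappa'}$ for some $\kappa'$ depending only on $\kappa$, and satisfy $1 \leq \EE(\Phi_\pm) \leq 5$. Apply Theorem \ref{thm1f} to both, with $\varepsilon/3$ in place of $\varepsilon$, and use $\Phi = \sigma(\Phi_+ - \Phi_-)/4$.
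\end{proof}

Finally, we show that a limiting distribution for statistics of $L$-functions always extends to a joint limiting distribution with the class group, provided that it is obtained from moments.

\begin{corollary} \label{cor4b}
Fix $\kappa$ and $N$. Let $q_j \to \infty$, let the odd integers $n_j$ grow sufficiently fast in terms of the $q_j$, and let $\deg S_j \leq \kappa$. Let $\Phi_{j,1},\hdots,\Phi_{j,r} \in \St_\kappa$ be real-valued functions on $\Pol_{n_j}$. Suppose that their mixed moments converge to those of a probability measure $\xi$ on $\mathbb{R}^r$ which is determined by its moments. Then the distributions of
$$
(\Cl_f[N^\infty], \Phi_{j,1}(f), \hdots, \Phi_{j,r}(f))
$$
converge weakly to $\nu \times \xi$.
\end{corollary}

\begin{proof}
By a diagonal argument, if $n_j$ grows fast enough, then Corollary \ref{cor4a} applies to $(q_j,n_j)$ for all large $j$, for each fixed complexity, each $G$ and each $\varepsilon$. A fixed monomial in the $\Phi_{j,i}$ has bounded complexity by Lemma \ref{lem3e}, and it has bounded mean square by assumption. So the probability that $\Cl_f[N^\infty] \cong G$ tends to $\nu(G)>0$, and the mixed moments conditioned on this event tend to those of $\xi$. By the method of moments, each conditional distribution converges to $\xi$. Since $\sum_G \nu(G)=1$, the result follows.
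\end{proof}

\end{document}
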